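\documentclass[12pt]{amsart}
\usepackage{enumerate,amssymb,geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\ba}[1]{\overline{#1}}
\newcommand{\cl}{\mathrm{cl}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
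\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\begin{abstract}
Let $p$ be a prime number, and $x$ a class supported in codimension $q\geq 1$ in the $K$-theory of a regular scheme. We prove that the $p$-th Adams operation satisfies $\psi^p(x)=p^qx_0+\cdots+px_{q-1}+x^p$, where $x_k$ is supported in codimension $q+k(p-1)$. The formula holds with integral coefficients. It needs no base field, no excellence assumption, no hypothesis on torsion, and no resolution of singularities.
\end{abstract}
\title{Atiyah's decomposition for regular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section*{Introduction}
Let $p$ be a prime number. For a finite complex with torsion-free cohomology, Atiyah determined how the Adams operation $\psi^p$ interacts with the skeletal filtration \cite[Proposition~5.6]{Ati66}. A class $x$ of filtration $2q>0$ satisfies
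\begin{equation}
\label{eq:atiyah}
\psi^p(x)=p^qx_0+p^{q-1}x_1+\cdots+px_{q-1}+x^p,
\end{equation}
where $x_k$ has filtration $2q+2k(p-1)$, and $x\mapsto x_k$ induces the $k$-th Steenrod operation. This formula contains two pieces of information. The powers of $p$ express the integrality properties of the Chern character. The fact that the sum stops at $x^p$ expresses the instability of the Steenrod operations.

Haution found an algebraic version of the first of these \cite[Theorem~6.2]{Hau12a}, and used it to build reduced Steenrod operations. His theorem concerns quasi-projective varieties over a field, and holds after inverting $p$. It assumes that cycles come from local complete intersection varieties, up to multiples prime to $p$. Gabber's alterations provide this in characteristic different from $p$. Without this assumption, integrality of the Chern character was obtained in codimension less than $p(p-1)$ in \cite{Hau12b}. Steenrod operations in characteristic $p$ have since been constructed by motivic methods \cite{Pri20,AE25}, and the motivic Steenrod algebra is determined in \cite{BH26}. For smooth varieties in characteristic zero, Vishik's symmetric operations \cite{Vis07,Vis16} are a close relative of \eqref{eq:atiyah} in algebraic cobordism.\\

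We prove the whole of \eqref{eq:atiyah}, for the filtration by codimension on the $K$-theory with supports of any regular scheme which is noetherian, separated and of finite dimension (Theorem~\ref{th:main}). The scheme may be non-excellent, and ramified of mixed characteristic. The prime $p$ is not inverted, and the groups may have torsion. We do not know of an earlier proof of this integral formula even for smooth varieties of characteristic $p$. Inverting $p$ gives Haution's theorem without its hypothesis, and over any regular base (Corollary~\ref{cor:hom}).\\

The proof has two parts. In the first, we represent every cycle by a projective quasi-smooth derived scheme (Theorem~\ref{th:res}). Such schemes are the generators of derived algebraic cobordism \cite{LS16,Ann23}. We start from a principalization theorem on $\Pp^n\times\Aa^m$ which uses only centres cut out by two equations. Its proof borrows the expansions of MacLane's theory of key polynomials \cite{Mac36}, and Teissier's idea of adding coordinates until toric blow-ups suffice (see \cite{Tev14}). A theorem of Popescu \cite{Pop19} then allows us to extend derived schemes across the points of a regular scheme, one at a time.

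In the second part we construct a substitute for the $p$-th power of such a derived scheme. The cyclic group is replaced by $\mu_p$, as is proposed for motivic cohomology in \cite[Remark~1.3]{AE25}. The Weil restriction along $\mu_p$ does not preserve properness. We compactify it inside a Hilbert scheme of points (for $p=2$, compare \cite{Vis07}), and observe that the boundary disappears modulo induced sheaves. No localization theorem is used, and this is why the result is exact on torsion.

\section{Notations}
Schemes are noetherian, separated and of finite Krull dimension. Regular schemes are assumed to be connected. We fix a prime number $p$, and write $\Z[\zeta]=\Z[s]/(1+s+\cdots+s^{p-1})$, where $\zeta$ is the class of $s$. If $X$ is a scheme over $M$ and $Z\subset M$ is closed, then $X_Z$ is the preimage of $Z$.\\

\paragraph{\bf Grothendieck groups}
We write $K_0(X)$ for the Grothendieck group of coherent sheaves, and $K^0_Z(X)$ for that of perfect complexes acyclic off a closed subset $Z$. There is a product $K^0_Z(X)\otimes K_0(X)\to K_0(Z)$, which identifies $K^0_Z(X)$ with $K_0(Z)$ when $X$ is regular.

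Gillet and Soul\'e \cite[\S4]{GS87} make $\bigoplus_ZK^0_Z(X)$ a (special) $\lambda$-ring, by applying exterior powers to the simplicial vector bundle attached to a complex in nonnegative degrees. This defines $\psi^p$. The $\lambda$-ring identities come from natural exact sequences of polynomial functors, so that they hold for equivariant complexes as well.\\

\paragraph{\bf Topological filtration}
Let $M$ be a regular scheme. For $V$ integral of finite type over $M$, with generic point lying over $m$, we put $\dim V=\trdeg(k(V)/k(m))-\dim\Oc_{M,m}$, as in \cite[\S20.1]{Ful98}. Sheaves supported in dimension $\leq d$ generate a subgroup $K_0(X)_{(d)}$, which is preserved by proper push-forwards. For $Z\subset M$ closed, we put
\[
F^qK^0_Z(M)=K_0(Z)_{(-q)}.
\]
This is the filtration by codimension in $M$. The operation $\psi^p$ acts on $F^q/F^{q+1}$ as multiplication by $p^q$ \cite[Proposition~5.3]{GS87}.

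\begin{lemma}
\label{lem:bundles}
Let $Z$ be a closed subset of a regular scheme $M$.
\begin{enumerate}[(i)]
\item If $M'\to M$ is a torsor under a vector bundle, then $K^0_Z(M)\to K^0_{M'_Z}(M')$ is an isomorphism of filtered groups.
\item Let $P=\Pp^n_M$ and $h=1-[\Oc(-1)]$. An element of $K^0_{P_Z}(P)$ is uniquely of the form $\sum_{i=0}^na_ih^i$ with $a_i\in K^0_Z(M)$. It lies in $F^q$ if and only if $a_i\in F^{q-i}$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Homotopy invariance and the projective bundle theorem give bijective filtered maps. They are surjective on the graded groups, because the corresponding maps of Chow groups are surjective \cite[Proposition~1.9, Theorem~3.3, \S20.1]{Ful98}. The filtrations being finite, the lemma follows.
\end{proof}

By the Jouanolou--Thomason trick \cite[Proposition~4.4]{Wei89}, there is always a torsor as in (i) with $M'$ affine.\\

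\paragraph{\bf Derived schemes}
We follow \cite{KR18}. Zero loci, and base changes of derived schemes, are understood in the derived sense, and $Y^{\cl}$ is the scheme underlying $Y$. A closed immersion $Y\to X$ is \emph{quasi-smooth of codimension $r$} if it is locally the zero locus of $r$ functions. Then $\Oc_Y$ is a perfect complex on $X$. A morphism is quasi-smooth if it is locally such an immersion followed by a smooth morphism. Its relative dimension is always the virtual one.

Assume that $X$ is an integral scheme, and that the ideal of $Y^{\cl}$ is invertible (resp.\ zero). After a linear change, local equations of $Y$ take the form $(d,0,\ldots,0)$ (resp.\ $(0,\ldots,0)$). Hence $\Ec=\pi_1\Oc_Y$ is a vector bundle of rank $r-1$ (resp.\ $r$) on $Y^{\cl}$, and
\begin{equation}
\label{eq:excess}
\pi_i\Oc_Y=\Lambda^i\Ec\quad\text{for all }i.
\end{equation}

\begin{lemma}
\label{lem:drop}
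Let $X$ be of finite type over a regular scheme, and $Y\to X$ a quasi-smooth closed immersion of codimension $r$. Then $[\Oc_Y]\cdot K_0(X)_{(d)}\subset K_0(Y^{\cl})_{(d-r)}$.
\end{lemma}
\begin{proof}
For each integral closed $V\subset X$ of dimension $\leq d$, choose any projective birational morphism $V'\to V$ with $V'$ integral. The push-forwards of the classes $[\Oc_{V'}]$ generate $K_0(X)_{(d)}$.

If $L$ is a line bundle, then $1-[L]$ lowers the filtration by one, since $L$ is generically trivial on each $V$. A vector bundle $\Ec$ acquires a complete flag on a suitable $V'$. Therefore $\lambda_{-1}(\Ec)=\sum(-1)^i[\Lambda^i\Ec]$ lowers the filtration by the rank of $\Ec$. To prove the lemma, choose $V'$ so that the ideal of $Y^{\cl}$ becomes invertible or zero, and apply this remark to \eqref{eq:excess}.
\end{proof}

\paragraph{\bf Weil restriction}
Let $\alpha\colon\Zc\to X$ be finite locally free of degree $p$, and $Y\to\Zc$ a quasi-smooth closed immersion of codimension $r\geq1$. The derived Weil restriction of $Y$ along $\alpha$ commutes with base change. If $Y$ is the zero locus of a section of a vector bundle $Q$, it is the zero locus of the corresponding section of $\alpha_*Q$. This is the case locally on $X$, because over a semilocal ring one can choose $r$ equations valid at all the maximal ideals. Thus the Weil restriction is a quasi-smooth closed immersion of codimension $pr$.

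\section{Blow-ups in codimension two}
Let $\sigma_1,\sigma_2$ be sections of line bundles $L_1,L_2$ on a derived scheme $Y$. In the bundle of lines of $L_1\oplus L_2$, let $Y'$ be the zero locus of the image of $(\sigma_1,\sigma_2)$ in $(L_1\oplus L_2)/\Oc(-1)$. We call $\rho\colon Y'\to Y$ an \emph{elementary modification}. It is proper, quasi-smooth of relative dimension zero, and commutes with base change. The quotient line bundle has degree one on the fibres, so that
\begin{equation}
\label{eq:rational}
R\rho_*\Oc_{Y'}=\Oc_Y.
\end{equation}
When $Y$ is a scheme and $(\sigma_1,\sigma_2)$ is a regular sequence, $\rho$ is the blow-up, and $\Oc(-1)$ is the line bundle of the exceptional divisor.

\begin{definition}
Let $L$ be a line bundle on $Y$. A \emph{tower over $(Y,L)$} is a finite sequence of elementary modifications in which, at each stage, $L_1$ and $L_2$ are \emph{tautological}. This means that they are products of integer powers of $L$ and of the bundles $\Oc_1(1),\Oc_2(1),\ldots$ introduced at the earlier stages.
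\end{definition}

If $L$ is ample relative to some base, then so is, at the top of a tower of height $k$,
\begin{equation}
\label{eq:ample}
L^{a_0}\otimes\Oc_1(a_1)\otimes\cdots\otimes\Oc_k(a_k)\qquad\text{for }a_0\gg a_1\gg\cdots\gg a_k>0.
\end{equation}

\begin{proposition}
\label{prop:tower}
Let $A=\Pp^n\times\Aa^m$ over $\Z$, and let $B\to A$ be a projective birational morphism with $B$ integral. There is a tower $T\to A$ over $(A,\Oc(1))$ which factors through $B$, and such that $T$ is an integral scheme.
\end{proposition}
\begin{proof}
Let $N=n+m$, let $x_1,\ldots,x_N$ be the affine coordinates, and $K_j=\Q(x_1,\ldots,x_j)$. We consider towers $T$ which are integral Cohen--Macaulay schemes birational to $A$. A subgroup $\Lambda\subset K_N^\times$ will be called \emph{resolved} if some such $T$ carries a finite family $\Dc$ of effective Cartier divisors with the following properties.
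\begin{enumerate}[(a)]
\item The intersection of any $k$ members is empty or of pure codimension $k$. The line bundles of the members are tautological.
\item The divisor of each element of $\Lambda$ is an integral combination of members.
\item Each member has at each point a local equation in $\Lambda$. Each local ring of $T$ is a localization of a subring generated by elements of $\Lambda$.
\end{enumerate}
The group generated by $-1$, the $x_i$ and finitely many prime numbers is resolved. Indeed one may take $T=A$, with the coordinate hyperplanes (including the one at infinity) and the fibres over these primes.

\smallskip\noindent\emph{Step 1: comparing divisors.}
Blowing up the intersection of two members $D_1,D_2$ is an elementary modification. Take as new family the exceptional divisor $E$, the divisors $D_1-E$ and $D_2-E$, and the preimages of the other members. Then (b) persists. So does (a), because $E$ is a $\Pp^1$-bundle over $D_1\cap D_2$, on which $D_1-E$ and $D_2-E$ cut out disjoint sections. So does (c), because the new coordinate is the quotient of two local equations.

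Let $\sum a_iD_i$ be a combination of members. Call $(D_i,D_j)$ a bad pair of weight $a_i-a_j$ if $a_i>0>a_j$ and $D_i\cap D_j\neq\emptyset$. Blow up a bad pair of maximal weight. This pair disappears. The coefficient $a_i+a_j$ of $E$ lies strictly between $a_j$ and $a_i$, and any other member meeting $E$ comes from one meeting both $D_i$ and $D_j$. Hence the new bad pairs have smaller weight. After finitely many steps there are no bad pairs, and further blow-ups create none. (This is the usual principalization of monomial ideals, compare \cite{Gow05}.)

Applying this to differences, we can make any finite set of combinations \emph{ordered}, that is, totally ordered near each point of $T$.

\smallskip\noindent\emph{Step 2: adding a polynomial.}
Let $\Lambda$ be resolved, and let $\Gc\subset\Lambda$ be a non-empty finite set of non-constant polynomials of $K_{j-1}[x_j]$. Assume that $\Lambda$ is contained in the group generated by $K_{j-1}^\times$, $\Gc$ and $x_{j+1},\ldots,x_N$. Let $0\neq g\in K_{j-1}[x_j]$, and for $\gamma\in\Gc$ write
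\begin{equation}
\label{eq:expansion}
g=\sum_la_{\gamma,l}\gamma^l,\qquad\deg a_{\gamma,l}<\deg\gamma.
\end{equation}
Assume that each non-zero $a_{\gamma,l}$ lies in $\Lambda$ and in $K_{j-1}^\times\cdot(\Gc\cup\{1\})$. We claim that the group generated by $\Lambda$ and $g$ is resolved.

By Step 1 we may assume that the divisors of all the non-zero terms $a_{\gamma,l}\gamma^l$ form an ordered set. Put, coefficient by coefficient,
\[
\Delta=\max_{\gamma}\,\min_l\,\dv(a_{\gamma,l}\gamma^l),\qquad H=\dv(g)-\Delta.
\]
The divisor $H$ is effective by \eqref{eq:expansion}. To see that $\Dc\cup\{H\}$ satisfies (a)--(c), we need only show that $H$ contains no generic point $\eta$ of an intersection of $k$ members of $\Dc$.

Suppose that it does, and let $d_1,\ldots,d_k\in\Lambda$ be equations of these members at $\eta$. There is a chain of primes $0=\mathfrak p_0\subset\cdots\subset\mathfrak p_k$ of $\Oc_{T,\eta}$ with $\mathfrak p_i$ minimal over $(d_1,\ldots,d_i)$, and $d_i\notin\mathfrak p_{i-1}$ by (a). Composing valuations along this chain, we obtain a valuation $v$ of $K_N$ centred at $\eta$, such that $v(d_1),\ldots,v(d_k)$ are linearly independent over $\Z$.

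For a subfield $K\subset K_N$, let $K^\flat$ be the fraction field of the graded ring of $v|_K$. For any field, let $\delta$ denote its transcendence degree over the prime field, increased by one in characteristic zero. We have $\delta(\Q^\flat)=1$. Elements whose initial forms are algebraically independent over $\Q^\flat$ are algebraically independent over $\Q$. Hence $\delta(K_{j-1}^\flat)\leq j$.

Let $\Phi\subset K_N^\flat$ be the field generated by the initial forms of the elements of $\Lambda$. Since $\eta\in H$, we have $v(g)>\min_lv(a_{\gamma,l}\gamma^l)$ for every $\gamma\in\Gc$. The terms of least value in \eqref{eq:expansion} therefore give a non-trivial algebraic equation for the initial form of $\gamma$, whose coefficients are initial forms of some $a_{\gamma,l}$. By induction on $\deg\gamma$, the initial forms of all $\gamma\in\Gc$ are algebraic over $K_{j-1}^\flat$. Thus
\[
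\delta(\Phi)\leq j+(N-j)=N.
\]
On the other hand $\Phi$ contains $k(\eta)$ by (c). It also contains the initial forms of the $d_i$, which are algebraically independent over $k(\eta)$ because their degrees are independent. By the dimension formula, $\delta(\Phi)\geq\delta(k(\eta))+k=N+1$. This contradiction proves the claim.

\smallskip\noindent\emph{Step 3: conclusion.}
We show by induction on $j$ that any finite subset of $K_j^\times$ lies in a resolved group generated by $x_{j+1},\ldots,x_N$ and by elements of $K_j^\times$. The case $j=0$ was noted above.

For $j>0$, choose a finite set of monic non-constant polynomials of $K_{j-1}[x_j]$, containing $x_j$, such that the given elements lie in the group generated by this set and $K_{j-1}^\times$. Enlarge the set so that, when one member is expanded in powers of another, each non-constant coefficient is proportional to a member. Expansions in a polynomial of degree $e$ only produce polynomials of degree $<e$. Treating the degrees in decreasing order, we therefore reach a finite set. List it as $g_1=x_j,g_2,\ldots$ by nondecreasing degree.

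Only finitely many constants of $K_{j-1}^\times$ have occurred in this process. By induction they lie in a resolved group generated by $x_j,\ldots,x_N$ and by elements of $K_{j-1}^\times$. We adjoin $g_2,g_3,\ldots$ in turn by Step 2, taking for $\Gc$ the set of the preceding polynomials. This completes the induction.

Finally embed $B$ in $\Pp^k_A$, and let $(\phi_0:\cdots:\phi_k)$, with $\phi_i\in K_N$, be its generic point. We have found a tower $T$ on which the divisors of the non-zero $\phi_i$ are combinations of members, and by Step 1 we may order them. Then $T\dashrightarrow B$ is a morphism.
\end{proof}

\section{Derived resolution of singularities}
We first extend a quasi-smooth closed immersion across a boundary, at the cost of an arbitrary modification of the ambient scheme.

\begin{proposition}
\label{prop:extend}
Let $A$ be an integral scheme, $A'\subsetneq A$ a regularly embedded closed subscheme, and $A^\circ\subset A$ a non-empty open subscheme. Let $Y\to A^\circ$ be a quasi-smooth closed immersion of codimension $r$, given with an $A$-morphism $Y\to A'$.

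Then there are a projective birational morphism $B\to A$ with $B$ integral, a quasi-smooth closed immersion $\ba Y\to B$ of codimension $r$, and an $A$-morphism $\ba Y\to A'$, which restrict over $A^\circ$ to $Y\times_AB$ with its two morphisms. The image of $\ba Y$ in $A$ lies in the closure of $Y$.
\end{proposition}
\begin{proof}
\emph{Step 1: the classical data.}
Let $B$ be obtained by blowing up the complement of $A^\circ$ and the schematic closure of $Y^{\cl}$. The preimage $B^\circ$ of $A^\circ$ is the complement of an effective Cartier divisor $\partial$, with local equation $u$. Replace $Y$ by its base change. Then $Y^{\cl}$ is a Cartier divisor in $B^\circ$. Let $D\subset B$ denote its schematic closure. We modify $B$ further, without changing $B^\circ$.

By \cite[Th\'eor\`eme~5.2.2]{RG71}, the vector bundle $\pi_1\Oc_Y$ extends to a blow-up of $D$ centred in $\partial$. Blowing up $B$ along the same centre, we may assume that it extends to a vector bundle $\Ec$ on $D$. This property is preserved by later modifications.

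Blowing up $D$, we obtain a Cartier divisor extending $Y^{\cl}$, with local equation $d$. Choose $a$ such that $(d:u^a)=(d:u^\infty)$ everywhere, and blow up the ideal $(d,u^a)$. After subtracting the exceptional divisor, we get the Cartier divisor with equation $d/u^a$ in the chart $\Oc[d/u^a]$. Its ring of functions is $\Oc/(d:u^\infty)$, so that it is the schematic closure of $Y^{\cl}$. We may thus assume that $D$ is a Cartier divisor, on which $u$ is not a zero divisor.

\smallskip\noindent\emph{Step 2: the derived structure.}
Put $\Ec_a=\Ec(a\partial)$ for $a\geq0$. For $W\subset B$ open, let $\Sc_a(W)$ be the space of quasi-smooth closed immersions $Y'\to W$ of codimension $r$ with $Y'^{\cl}=D\cap W$, equipped with an isomorphism $\pi_1\Oc_{Y'}\simeq\Ec_a|_W$. Put $\Sc(W)=\Sc_0(W\cap B^\circ)$. These are Zariski sheaves, and there are restriction maps $\Sc_a\to\Sc$.

Call $W$ small if it is affine, $D$ and $\partial$ are principal on it, and $\Ec$ is free. Let $W$ be small, $d$ an equation of $D$, and $\Omega\to W$ the zero locus of $r-1$ zero functions. A $W$-morphism $Y'\to D\times_W\Omega$ consists of a path from $d$ to $0$ and of $r-1$ loops in $\Oc(Y')$ \cite[Lemma~2.3.5]{KR18}. If the loops represent a basis of $\Ec_a$, this morphism is an isomorphism by \eqref{eq:excess}. Thus $\Sc_a(W)$ is connected. The same description computes the automorphisms inducing the identity on $\pi_1$, and gives
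\[
\pi_1\Sc_a(W)=\Ec_a,\qquad\pi_i\Sc_a(W)=\Lambda^i\Ec_a\oplus\Hom(\Ec_a,\Lambda^i\Ec_a)\quad(i\geq2),
\]
where sheaves stand for their sections over $W$. The same holds for $\Sc(W)$, with $\Ec[1/u]$ in place of $\Ec_a$.

For any $W$ and $Y'\in\Sc_a(W)$, define a functor on derived $W$-schemes by
\[
Y'_+(S)=Y'(S)\times_{Y'(S\times_B\partial)}D(S\times_B\partial).
\]
It agrees with $Y'$ over $B^\circ$. If $Y'=D\times_W\Omega$, the fibre sequence $\Oc(S)\xrightarrow{u}\Oc(S)\to\Oc(S\times_B\partial)$ shows that $Y'_+\simeq D\times_W\Omega$, and that $Y'_+\to Y'$ is multiplication by $u$ on $\Omega$. Hence $Y'\mapsto Y'_+$ is a morphism $\Sc_a\to\Sc_{a+1}$ over $\Sc$.

For $W$ small, the images in $\pi_*\Sc(W)$ of the groups displayed above are the sums of $u^{-ai}\Lambda^i\Ec$ (for $i\geq1$) and $u^{-a(i-1)}\Hom(\Ec,\Lambda^i\Ec)$ (for $i\geq2$). The maps are injective, and their images are exhaustive. So $\colim_a\Sc_a(W)\to\Sc(W)$ is an equivalence. The scheme $B$ has a finite cover by small open sets, their intersections are small, and filtered colimits commute with finite limits. The equivalence therefore holds for $W=B$. Thus $Y$ extends to some $Y_a\in\Sc_a(B)$.

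\smallskip\noindent\emph{Step 3: the morphism to $A'$.}
Put $Y_{b+1}=(Y_b)_+$ for $b\geq a$, and let $j\colon B^\circ\to B$ be the inclusion. Comparing homotopy sheaves, we find
\[
\colim_b\Oc_{Y_b}=\Oc_D\times_{j_*\Oc_{Y^{\cl}}}j_*\Oc_Y.
\]
The morphism $D\to A$ factors through $A'$, because $Y^{\cl}$ is schematically dense in $D$. Together with $Y\to A'$, this gives an $A$-morphism $\lim_bY_b\to A'$. A regular embedding is of finite presentation in the derived sense, so this morphism factors through some $Y_b$. Take $\ba Y=Y_b$.
\end{proof}

The next lemma is the place where regularity is essential.

\begin{lemma}
\label{lem:regular}
Let $X\to A$ be a closed immersion of regular schemes, and $Y\to X$ a morphism of derived schemes. If $Y\to A$ is quasi-smooth, then so is $Y\to X$.
\end{lemma}
\begin{proof}
Working locally on $Y$, and multiplying $X$ and $A$ by an affine space, we may assume that $Y\to X$ is a closed immersion. It is of finite presentation. At a point $y\in Y$, the fibre of the shifted cotangent complex $\mathbb L_{Y/X}[-1]$ is the cone of the map of conormal spaces $N^\vee_{X/A}(y)\to N^\vee_{Y/A}(y)$. The composite of this map with $N^\vee_{Y/A}(y)\to\mathfrak m_{A,y}/\mathfrak m_{A,y}^2$ is injective, since $X$ is regular. Hence $\mathbb L_{Y/X}[-1]$ is locally free, and we conclude by \cite[Proposition~2.3.8]{KR18}.
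\end{proof}

\begin{proposition}
\label{prop:compact}
Let $X$ be a regular affine scheme of finite type over $\Z$, let $U\subset X$ be open, and let $Y\to\Pp^n_U$ be a quasi-smooth closed immersion of codimension $n+q$. There are a tower $Y'$ over $(Y,\Oc(1))$, and a proper quasi-smooth morphism $\ba{Y'}\to X$ of relative dimension $-q$ extending $Y'\to U$. Its image lies in the closure of the image of $Y$. The tautological line bundles extend to $\ba{Y'}$ in such a way that the bundles \eqref{eq:ample} are ample.
\end{proposition}
\begin{proof}
Embed $X$ as a proper closed subscheme of $\Aa^m_\Z$. Apply Proposition~\ref{prop:extend} to $A=\Pp^n\times\Aa^m$ and $A'=\Pp^n_X$, with $A^\circ$ the complement of the preimage of $X\smallsetminus U$. This gives $\ba Y\to B$. Let $T\to B$ be given by Proposition~\ref{prop:tower}, and put $Y'=Y\times_AT$ and $\ba{Y'}=\ba Y\times_BT$. Then $\ba{Y'}\to T$ is a quasi-smooth closed immersion, and $T\to\Aa^m$ is proper and quasi-smooth. The composite factors through $X$, by way of $\ba Y\to A'$. By Lemma~\ref{lem:regular}, the morphism $\ba{Y'}\to X$ is quasi-smooth. Its relative dimension is $-q$, because $T\to A$ has relative dimension zero. The required line bundles are restricted from $T$.
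\end{proof}

\begin{theorem}
\label{th:res}
Let $M$ be a regular affine scheme, and $Z\subset M$ an integral closed subscheme of codimension $q$. There is a quasi-smooth closed immersion $Y\to\Pp^n_M$ of codimension $n+q$, such that $f\colon Y\to M$ has image $Z$, and $Rf_*\Oc_Y\simeq\Oc_Z$ at the generic point of $Z$.
\end{theorem}
\begin{proof}
Let $U\subset M$ be an open subset containing the generic point of $Z$. Call $U$ good if there is a proper quasi-smooth morphism $f\colon Y\to U$ of relative dimension $-q$, with image in $Z$, having the stated property at the generic point, and admitting a relatively ample line bundle $L$.

In this situation a power of $L$ defines a closed immersion $Y\to\Pp^n_U$. Indeed $\Oc_Y$ has finitely many homotopy sheaves. By Serre's vanishing theorem, for large $a$ the complex $Rf_*L^a$ is connective, with $\pi_0$ the direct image of $L^a|_{Y^{\cl}}$. As $U$ is quasi-affine, this $\pi_0$ is generated by global sections of the complex. It will therefore suffice to prove that $M$ is good.

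Near its generic point $Z$ is regularly embedded, so that good subsets exist. Let $U$ be a maximal one, and suppose that there is a point $m\in M\smallsetminus U$. We may assume that $Y\subset\Pp^n_U$ and $L=\Oc(1)$.

Popescu's theorem \cite{Pop19} states that every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\Z$. Each of the latter is a localization of a regular finitely generated ring. We apply this to $\Oc_{M,m}$. All our data are of finite presentation, so we can descend them and then spread out. We obtain a principal open neighbourhood $U'=\{u\neq0\}$ of $m$, a morphism from $U'$ to a regular affine scheme $X$ of finite type over $\Z$, an open subset $U_0\subset X$, a closed subset $Z_0\subset X$, and a quasi-smooth closed immersion $Y_0\to\Pp^n_{U_0}$ of codimension $n+q$ lying over $Z_0$. These pull back to $U\cap U'$, $Z\cap U'$ and $Y|_{U\cap U'}$ respectively.

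Apply Proposition~\ref{prop:compact} to $Y_0$, and pull back to $U'$. We get a proper quasi-smooth morphism $Y''\to U'$ of relative dimension $-q$, with image in $Z$, whose restriction to $U\cap U'$ is a tower over $(Y|_{U\cap U'},L)$.

This tower extends to a tower $Y'$ over $(Y,L)$. Indeed at each stage the two line bundles extend, being tautological. The two sections extend after multiplication by a power of $u$, and this does not change the modification over $U'$.

Glue $Y'$ and $Y''$ over $U\cap U'$. The tautological line bundles glue too, and a suitable bundle \eqref{eq:ample} is relatively ample on both pieces. The property at the generic point of $Z$ is preserved, by \eqref{eq:rational}. Thus $U\cup U'$ is good, a contradiction.
\end{proof}

We shall need the following consequence. It is classical for smooth varieties (see \cite{Gil05}), and with rational coefficients \cite{GS87}.

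\begin{corollary}
\label{cor:mult}
For closed subsets $Z,W$ of a regular scheme $M$, we have
\[
F^aK^0_Z(M)\cdot F^bK^0_W(M)\subset F^{a+b}K^0_{Z\cap W}(M).
\]
The pull-back along any morphism of regular schemes preserves the filtration.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:bundles} we may assume that $M$ (in the second statement, the target) is affine. For $V\subset Z$ integral and closed, let $x_V=[Rf_*\Oc_Y]\in K^0_V(M)$ be given by Theorem~\ref{th:res}. It differs from $[\Oc_V]$ by a class with smaller support. Hence $F^aK^0_Z(M)$ is generated by the $x_V$ with $V$ of codimension $\geq a$. Let $\pi\colon\Pp^n_M\to M$ be the projection. Then $x_V\cdot y=\pi_*([\Oc_Y]\cdot\pi^*y)$, and the first statement follows from Lemma~\ref{lem:drop}. The pull-back of $x_V$ is the class attached to the base change of $Y$, so the second statement follows from the same lemma.
\end{proof}

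\section{Actions of \texorpdfstring{$\mu_p$}{mu p}}
Let $G=\mu_p$. In this section a $G$-scheme is a quasi-projective scheme over a fixed affine base, with an action of $G$ over that base. It is covered by invariant affine open subschemes. On these the action is a $\Z/p$-grading, and equivariant sheaves are graded modules. We write $s$ for the standard character of $\Gm$ and of $G$.\\

\paragraph{\bf Induced sheaves}
The action $\alpha\colon G\times X\to X$ is finite locally free of degree $p$. It is equivariant when $G$ acts on $G\times X$ by translation on the first factor. For a sheaf $\Fc$ on $X$, we put $\Ind\Fc=\alpha_*(\Oc_G\boxtimes\Fc)$. These \emph{induced} sheaves are the equivariant modules over $\Ind\Oc_X=\Oc_X[z]/(z^p-1)$. Therefore an equivariant coherent sheaf is induced if and only if
\begin{equation}
\label{eq:induced}
\text{it has an automorphism $\tau$, homogeneous of non-zero degree, with $\tau^p=1$.}
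\end{equation}

Let $\Kb(X)$ be the Grothendieck group of equivariant coherent sheaves, modulo the classes of induced ones. It is a $\Z[\zeta]$-module, equal to $\Z[\zeta]\otimes K_0(X)$ when the action is trivial. By \eqref{eq:induced}, proper push-forwards, flat pull-backs and products with equivariant perfect complexes (with supports) descend to $\Kb$. For an invariant closed subscheme $W\subset X$, the localization sequences give an exact sequence
\[
\Kb(W)\to\Kb(X)\to\Kb(X\smallsetminus W)\to0.
\]
We refer to \cite{Tho87} for localization and homotopy invariance in equivariant $K$-theory.

\begin{lemma}
\label{lem:gen}
The $\Z[\zeta]$-module $\Kb(X)$ is generated by the classes $[\Oc_V]$, where $V$ runs over the invariant closed subschemes which are integral as schemes.
\end{lemma}
\begin{proof}
By d\'evissage, it is generated by the classes $[\Oc_V]$, where $V$ is invariant, $V/G$ is integral, and the non-zero homogeneous functions on $V$ are not zero divisors. Inverting these functions gives a graded ring $k$, whose degree zero part $k_0$ is a field. Either $k=k_0$, or $k=k_0[z]/(z^p-a)$ with $z$ of degree one and $a\in k_0^\times$. So $k$ is a field and $V$ is integral, unless $a=b^p$ for some $b\in k_0$. In that case $\tau=z/b$ shows that $\Oc_V$ is induced on a dense open subset, so that its class comes from a smaller subscheme. We conclude by noetherian induction.
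\end{proof}

\paragraph{\bf A compactification}
Let $X$ be a $G$-scheme, and $X'\to X$ a projective morphism, where no action on $X'$ is given. The composite $G\times X'\to G\times X\xrightarrow{\alpha}X$ is equivariant. Its Hilbert scheme of subschemes of degree $p$ is a $G$-scheme $\Hilb(X')$, projective over $X$. Let $R(X')\subset\Hilb(X')$ be the invariant open subscheme where the universal subscheme maps isomorphically onto the base change of $G\times X$. It is the Weil restriction of $G\times X'$ along $\alpha$. Evaluation at $1\in G$ gives an $X$-morphism $e\colon R(X')\to X'$.

\begin{lemma}
\label{lem:boundary}
For every invariant closed subscheme $W\subset\Hilb(X')$, the restriction $\Kb(W)\to\Kb(W\cap R(X'))$ is bijective.
\end{lemma}
\begin{proof}
By localization and Lemma~\ref{lem:gen}, it suffices to show that every integral invariant closed subscheme $V$ of $\Hilb(X')$ meets $R(X')$. The group $G$ acts on the spectrum of the field $k=k(V)$. The universal subscheme $\Zc_k$ maps equivariantly to $G\times\Spec k$, on which $G$ acts by translation. Its schematic image is invariant and non-empty, hence is the whole of $G\times\Spec k$. Both schemes have degree $p$ over $k$, so the morphism is an isomorphism.
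\end{proof}

Assume that $X$ is integral, and that $X'\to X$ is an isomorphism over a non-empty open subset $U$. Shrinking $U$, we may assume that it is invariant. Over $U$ we have $\Hilb(X')=U$, and we write $X^+$ for the schematic closure of $U$ in $\Hilb(X')$. This is an integral $G$-scheme, projective and birational over $X$. The open subscheme $X^+\cap R(X')$ maps to $X'$, and has the same groups $\Kb$ as $X^+$.\\

\paragraph{\bf Norms}
Let $W$ be an invariant closed subscheme of a $G$-scheme $X$. For $y\in K^0_W(X)$, consider the equivariant class with supports in $W$
\[
\nu(y)=(-1)^{p-1}\lambda^p(\Ind y).
\]
For a line bundle $L$, let $\Nm L=\det(\Ind L)\otimes\det(\Ind\Oc_X)^{-1}$ be its norm along $\alpha$. It is an equivariant line bundle, and is multiplicative in $L$.

\begin{lemma}
\label{lem:nu}
As an operator $\Kb(X)\to\Kb(W)$, the class $\nu(y)$ is additive in $y$. If $L$ is a line bundle, then $\nu[L]$ acts as $\Nm L$. If $a\in K^0_W(X)$ is pulled back along an invariant morphism, then $\nu(a\cdot[L])$ acts as $\psi^p(a)\cdot\Nm L$.
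\end{lemma}
\begin{proof}
Represent $y$ by a complex of vector bundles in nonnegative degrees. For $0<i<p$, the complex defining $\lambda^i(\Ind y)$ has the automorphism $\Lambda^iz$, of non-zero degree. By \eqref{eq:induced} it acts as zero. Additivity then follows from the formula for $\lambda^p$ of a sum.

The determinant of $\Ind\Oc_X$ is $s^{p(p-1)/2}$, which acts as $(-1)^{p-1}$. This gives the second statement.

For the third, let $w=[\Ind L]$, so that $\Ind(a\cdot[L])=aw$. In any $\lambda$-ring
\[
\lambda^p(aw)=\sum_\mu m_\mu(a)\,\lambda^{\mu_1}(w)\lambda^{\mu_2}(w)\cdots,
\]
where $\mu$ runs over the partitions of $p$, and $m_\mu$ is the operation given by the monomial symmetric function. All terms act as zero except $m_{(p)}(a)\lambda^p(w)=\psi^p(a)\lambda^p(w)$.
\end{proof}

Let $Y\to X$ be a quasi-smooth closed immersion of positive codimension, not assumed to be invariant. We write $Y^\natural\to X$ for the Weil restriction of $G\times Y$ along $\alpha$. It is an equivariant quasi-smooth closed immersion, the derived intersection of the translates of $Y$.

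\begin{proposition}
\label{prop:compare}
If $Y$ is supported in $W$, then $\nu[\Oc_Y]$ and $[\Oc_{Y^\natural}]$ define the same operator $\Kb(X)\to\Kb(W)$.
\end{proposition}
\begin{proof}
The difference $\varepsilon(Y)$ of the two classes commutes with equivariant base change.

First assume that $W=X$, and that $Y$ is the zero locus of a section of a vector bundle $Q$. Then
\[
\varepsilon(Y)=\nu\big(\lambda_{-1}(Q^\vee)\big)-\lambda_{-1}\big((\Ind Q)^\vee\big).
\]
If $Q$ has a complete flag with quotients $L_i$, both terms act as $\prod_i(1-\Nm L_i^{-1})$, by Lemma~\ref{lem:nu} and its proof. In general, for each integral invariant closed $V\subset X$, choose a projective birational $V'\to V$ on which $Q$ has a complete flag. By Lemma~\ref{lem:gen} and noetherian induction, the push-forwards of the classes $[\Oc_{V^+}]$ generate $\Kb(X)$. The class $\varepsilon(Y)\cdot[\Oc_{V^+}]$ vanishes on $V^+\cap R(V')$, where $Q$ has a complete flag. Hence it vanishes, by Lemma~\ref{lem:boundary}.

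In the general case, by Lemma~\ref{lem:gen} we may assume that $X$ is integral, and we must show that $\varepsilon(Y)\cdot[\Oc_X]=0$. Let $X'$ be the blow-up of $Y^{\cl}\times0$ in $X\times\Aa^1$. It maps to the derived blow-up of $Y\times0$, in which $Y\times\Aa^1$ is embedded by deformation to the normal bundle $N$ \cite[\S4.1]{KR18}. By base change we get a quasi-smooth closed immersion $Y'\to X'$, lying over $Y$, and equal to $Y\times\Gm$ over $\Gm$. The fibre $X'_0$ is the union of two closed subsets. The first is the blow-up of $Y^{\cl}$ in $X$, and does not meet $Y'$. The second maps to $\Pp(N\oplus\Oc)$. It lies over $W$, and on it $Y'$ is the zero locus of a section of the tautological quotient bundle.

Let $G$ act trivially on $\Aa^1$, and form $X^+\to X\times\Aa^1$ from $X'$. It is an isomorphism over $X\times\Gm$. Put $X''=X^+\cap R(X')$, let $Y''\to X''$ be the base change of $Y'$, and let $W^+,W''$ be the preimages of $W$. By Lemma~\ref{lem:boundary} we have a class
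\[
\varepsilon(Y'')\cdot[\Oc_{X''}]\in\Kb(W'')=\Kb(W^+).
\]
Push it forward to $\Kb(W\times\Aa^1)$. By homotopy invariance, the result has the same restriction at $1$ and at $0$. At $1$ we find $\varepsilon(Y)\cdot[\Oc_X]$. At $0$ we find the push-forward of
\[
\varepsilon(Y'')\cdot[\Oc_{X''_0}]\in\Kb(W''_0)=\Kb(W^+_0).
\]
By Lemma~\ref{lem:gen}, the class $[\Oc_{X''_0}]$ is a combination of classes $[\Oc_V]$ with $V$ integral and invariant. Each $V$ maps to one of the two parts of $X'_0$. For the first part, the base change of $Y''$ to $V$ is empty. For the second, $V$ lies in $W''_0$, and we are in the case already treated. Hence $\varepsilon(Y'')\cdot[\Oc_V]=0$ for every $V$.
\end{proof}

Now let $M$ be a regular affine scheme with the trivial action, $Z\subset M$ closed, and $\pi\colon P=\Pp^n_M\to M$. The scheme $R=R(P)$ of morphisms $G\to P$ is smooth over $M$, but in general not proper. Lemma~\ref{lem:boundary} nevertheless provides a push-forward
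\[
\pi_!\colon\Kb(R_Z)=\Kb(\Hilb(P)_Z)\to\Kb(Z)=\Z[\zeta]\otimes K^0_Z(M).
\]

\begin{proposition}
\label{prop:rr}
For every $y\in K^0_{P_Z}(P)$, we have $\pi_!\big(\nu(e^*y)\cdot[\Oc_R]\big)=\psi^p(\pi_*y)$.
\end{proposition}
\begin{proof}
Write $y=\sum_{j=0}^n\pi^*a_j\cdot[\Oc(-j)]$ with $a_j\in K^0_Z(M)$, so that $\pi_*y=a_0$. By Lemma~\ref{lem:nu} and the projection formula, the left-hand side is $\sum_j\psi^p(a_j)\,c_j$, where
\[
c_j=\pi_![\Nm e^*\Oc(-j)]\in\Z[\zeta]\otimes K^0(M).
\]
The schemes $R$ and $\Hilb(P)$, and this line bundle, are defined over $\Z$. There the line bundle extends to an equivariant coherent sheaf on the Hilbert scheme, which we may take flat over $\Z$. By base change, $c_j$ is the image of an element of $\Z[\zeta]\otimes K^0(\Spec\Z)=\Z[\zeta]$, and this element can be computed over $\mathbb C$. Over $\mathbb C$ we have $R=(\Pp^n)^p$, and the line bundle is $\Oc(-j)^{\boxtimes p}$. Hence $c_0=1$, and $c_j=0$ for $0<j\leq n$.
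\end{proof}

\section{Atiyah's decomposition}
We now attach to a derived resolution a Laurent polynomial, which interpolates between the $p$-th power and the Adams operation.

\begin{proposition}
\label{prop:power}
Let $M$ be a regular affine scheme, $Z\subset M$ closed, and $q\geq1$. Let $Y\to P=\Pp^n_M$ be a quasi-smooth closed immersion of codimension $n+q$ lying over $Z$, and put $x=\pi_*[\Oc_Y]$. There is an element $\xi\in K^0_Z(M)[s,s^{-1}]$ such that:
\begin{enumerate}[(i)]
\item the coefficient of $(1-s)^i$ in the expansion of $\xi$ at $s=1$ lies in $F^{pq-i}K^0_Z(M)$;
\item $\xi(1)=x^p$;
\item $\xi(\zeta)=\psi^p(x)$ in $\Z[\zeta]\otimes K^0_Z(M)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $C=\Aa^p_M$ be the space of monic polynomials of degree $p$ in a variable $z$, and $\Sigma\to C$ the zero scheme of the universal polynomial. The group $\Gm$ acts on both by scaling $z$. Consider the Hilbert scheme of subschemes of degree $p$ of $P\times_M\Sigma$ over $C$. The graphs of morphisms $\Sigma\to P$ form an open subscheme. Being a Weil restriction of $\Pp^n$, it is smooth of relative dimension $pn$ over $C$. Let $H$ be its schematic closure, which is projective over $C$, and let $\Zc\to H$ be the universal subscheme.

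Let $H_Y\to H$ be the Weil restriction of $\Zc\times_PY$ along $\Zc\to H$. It is a $\Gm$-equivariant quasi-smooth closed immersion of codimension $p(n+q)$, lying over $Z$. We define $\xi$ as the push-forward of $[\Oc_{H_Y}]$ to the equivariant group
\[
K_0^{\Gm}(C_Z)=K_0(Z)[s,s^{-1}].
\]

(i) Twist the construction by the $\Gm$-torsor over $\Pp^i_M$ which turns $s$ into $\Oc(-1)$. Then $C$ becomes a vector bundle $\widetilde C$ over $\Pp^i_M$, and $H$ becomes a projective $\widetilde C$-scheme of dimension $\dim\widetilde C+pn$. The class $\xi$ becomes the pull-back to $\widetilde C$ of $\xi(1-h)$. By Lemma~\ref{lem:drop} it lies in $F^{pq}$, and we conclude by Lemma~\ref{lem:bundles}.

(ii) Over the locus of separable polynomials, the scheme of graphs is proper, hence equal to $H$. Let $g=\prod_{i=1}^{p-1}(1-u^i)$ and $M'=M\times\Spec\Z[u,1/ug]$. The polynomial $\prod_{i=1}^p(z-u^i)$ defines a morphism from $M'$ to this locus. The base change of $H_Y$ is $Y\times_M\cdots\times_MY\times_MM'$, with $p$ factors $Y$. By the K\"unneth formula, $\xi(1)$ and $x^p$ have the same image in $K_0(M'_Z)$. But $K_0(Z)\to K_0(M'_Z)$ is injective, since specialization at $u=0$ is a retraction.

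(iii) The polynomial $z^p-1$ is a section of $C$ fixed by $G$. It is cut out by a regular sequence of $G$-homogeneous functions; let $\kappa$ be the class of its Koszul complex. By the projection formula, $\xi(\zeta)$ is the push-forward of the class $\kappa\cdot[\Oc_{H_Y}]$, which we view in $\Kb(\Hilb(P)_Z)$. The scheme of graphs is smooth over $C$, with fibre $R$. The restriction of this class to $R_Z$ is therefore $[\Oc_{(e^{-1}Y)^\natural}]\cdot[\Oc_R]$. By Propositions~\ref{prop:compare} and~\ref{prop:rr},
\[
\xi(\zeta)=\pi_!\big([\Oc_{(e^{-1}Y)^\natural}]\cdot[\Oc_R]\big)=\pi_!\big(\nu(e^*[\Oc_Y])\cdot[\Oc_R]\big)=\psi^p(x).\qedhere
\]
\end{proof}

\begin{theorem}
\label{th:main}
Let $M$ be a regular scheme, $Z\subset M$ a closed subset, and $p$ a prime number. Let $q\geq1$ and $x\in F^qK^0_Z(M)$. There are elements $x_k\in F^{q+k(p-1)}K^0_Z(M)$ such that, in $K^0_Z(M)$,
\[
\psi^p(x)=x^p+\sum_{k=0}^{q-1}p^{q-k}x_k\qquad\text{and}\qquad x_0=x\mod F^{q+1}K^0_Z(M).
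\]
Moreover $x^p\in F^{pq}K^0_Z(M)$.
\end{theorem}
\begin{proof}
The last statement follows from Corollary~\ref{cor:mult}. By Lemma~\ref{lem:bundles} we may assume that $M$ is affine. Shrinking $Z$, we may assume that it has codimension $\geq q$. Then $F^q/F^{q+1}$ is the free abelian group on the components of $Z$ of codimension $q$, and $\psi^p$ acts on it by $p^q$. So the congruence for $x_0$ will follow from the formula. Put
\[
\Gamma^q=\sum_{k=0}^{q-1}p^{q-k}F^{q+k(p-1)}.
\]
We must show that $\psi^p(x)-x^p\in\Gamma^q$.

We have $pF^{pq}\subset\Gamma^q$ and $\Gamma^{q+1}\subset\Gamma^q$. By the first inclusion and Corollary~\ref{cor:mult}, the map $x\mapsto\psi^p(x)-x^p$ from $F^q$ to $F^q/\Gamma^q$ is additive. It thus suffices to treat the generators $x_V$ from the proof of that corollary. By the second inclusion, we may assume that $Z=V$ has codimension exactly $q$.

Let $\xi$ be given by Proposition~\ref{prop:power}. Put $t=1-\zeta$ and $c=q(p-1)$. Expanding $\xi$ at $s=1$ to the order $c$, and evaluating at $\zeta$, we get
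\begin{equation}
\label{eq:taylor}
\psi^p(x)-x^p=\sum_{i=1}^{c-1}t^i\xi_i+t^c\eta,\qquad\xi_i\in F^{pq-i},\quad\eta\in\Z[\zeta]\otimes F^q.
\end{equation}
Let $\ell\colon\Z[\zeta]\to\Z$ be the coefficient of $1$ in the basis $1,t,\ldots,t^{p-2}$. It maps the ideal $(t)$ into $\Z\cap(t)=p\Z$. For $1\leq i\leq c$, let $m$ be the integer such that $(m-1)(p-1)<i\leq m(p-1)$. Since $(t^{p-1})=(p)$, the map $\ell$ sends the ideal $(t^i)$ into $p^m\Z$. Also $1\leq m\leq q$, and $pq-i\geq q+(q-m)(p-1)$. Therefore $\ell\otimes\mathrm{id}$ maps each term on the right of \eqref{eq:taylor} into $\Gamma^q$. It fixes the left-hand side, and the theorem follows.
\end{proof}

\section{Homological and reduced operations}
Let $S$ be a regular scheme, and $X$ a closed subscheme of an open subscheme $M\subset\Pp^m_S$. Dimensions are taken relative to $S$. As in \cite[\S6]{Hau12a}, the homological Adams operation on $K_0(X)=K^0_X(M)$ is
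\[
\psi_p(x)=\theta^p(-T_{M/S})\cdot\psi^p(x)\in\Z[1/p]\otimes K_0(X),
\]
where $\theta^p$ is the multiplicative class given on line bundles by $\theta^p(L)=1+[L]^{-1}+\cdots+[L]^{1-p}$. When $S$ is the spectrum of a field, the next statement is \cite[Theorem~6.2]{Hau12a} without the assumption that $X$ is generated by $p$-regular classes.

\begin{corollary}
\label{cor:hom}
Let $x\in K_0(X)_{(d)}$. There are elements $y_k\in K_0(X)_{(d-k(p-1))}$, with $y_0=x$ modulo $K_0(X)_{(d-1)}$, such that
\[
\psi_p(x)=\sum_{k\geq0}p^{-d-k}\otimes y_k.
\]
\end{corollary}
\begin{proof}
Enlarging $m$, we may assume that $q=m-d\geq1$. We have $\theta^p(\Oc(1))=p\,v(h)+(-h)^{p-1}$, for an integral polynomial $v$ with $v(0)=1$. As $h$ is nilpotent,
\[
\theta^p(-T_{M/S})=p\cdot\theta^p(\Oc(1))^{-m-1}=\sum_{i\geq0}p^{-m-i}h^{i(p-1)}v_i(h),
\]
for integral polynomials $v_i$ with $v_0(0)=1$. Let the $x_j$ be given by Theorem~\ref{th:main}, with $x_q=x^p$ and $x_j=0$ for $j>q$. Take $y_k=\sum_{i+j=k}h^{i(p-1)}v_i(h)\,x_j$.
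\end{proof}

The elements $x_k$ of Theorem~\ref{th:main} are not unique. Following \cite[\S7]{Hau12a}, we obtain operations by passing to a scheme without torsion. Here any morphism of regular schemes may play the role of the extension to a splitting field.

\begin{corollary}
\label{cor:reduced}
Let $\ba M\to M$ be a morphism of regular schemes such that $\gr K^0(\ba M)$ is torsion-free. The assignments $x\mapsto x_k$ induce additive operations $S^k$ of degree $k(p-1)$ on the ring
\[
\mathrm{im}\big(\Z/p\otimes\gr K^0(M)\to\Z/p\otimes\gr K^0(\ba M)\big).
\]
The total operation $\sum_kS^k$ is a ring homomorphism, and $S^0$ is the identity. If $x$ has degree $q$, then $S^q(x)=x^p$, and $S^k(x)=0$ for $k>q$.
\end{corollary}
\begin{proof}
The rings, and the map between them, exist by Corollary~\ref{cor:mult}. Every $x\in F^q$ has a decomposition $\psi^p(x)=\sum_{k=0}^qp^{q-k}x_k$ with $x_k\in F^{q+k(p-1)}$, the case $q=0$ being trivial.

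Suppose that $\sum_kp^{q-k}u_k=0$ in $K^0(\ba M)$, with $u_k\in F^{q+k(p-1)}$. Fix $k$, and put $j=q+k(p-1)$ and $w=\sum_{i<k}p^{k-1-i}u_i$. Since $K^0(\ba M)/F^{j+1}$ is torsion-free, $u_k+pw\in F^{j+1}$. Since $K^0(\ba M)/F^j$ is torsion-free, $w\in F^j$. So $u_k$ vanishes in $\Z/p\otimes\gr^jK^0(\ba M)$.

Hence, for $x\in F^qK^0(\ba M)$, the class of $x_k$ does not depend on the decomposition, and is additive in $x$. It vanishes for $x\in F^{q+1}$. Indeed a decomposition $(x'_k)$ at level $q+1$ gives one at level $q$, with $x_k=px'_k$ for $k<q$ and $x_q=px'_q+x'_{q+1}$. This defines $S^k$ on $\Z/p\otimes\gr K^0(\ba M)$. Decompositions pull back from $M$, so that $S^k$ preserves the image. The product of decompositions of $x$ and $y$ is a decomposition of $xy$, which gives multiplicativity. The remaining statements are read off from Theorem~\ref{th:main}.
\end{proof}

\begin{example}
Let $M=\ba M=(\Pp^p)^q$ over a field, and $x=h_1\cdots h_q$. The total operation sends $x$ to $\prod_i(h_i+h_i^p)$, so that $S^k(x)\neq0$ for $0\leq k\leq q$. Thus no $x_k$ can be chosen in $pF^{q+k(p-1)}+F^{q+k(p-1)+1}$. Each power of $p$ and each filtration index in Theorem~\ref{th:main} is therefore optimal.
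\end{example}

\begin{thebibliography}{Hau12b}

\bibitem[AE25]{AE25}
T.~Annala and E.~Elmanto.
Motivic Steenrod operations at the characteristic via infinite ramification.
arXiv:2506.05585, 2025.

\bibitem[Ann23]{Ann23}
T.~Annala.
Algebraic Spivak's theorem and applications.
\emph{Geom. Topol.}, 27, 2023.

\bibitem[Ati66]{Ati66}
M.~F. Atiyah.
Power operations in $K$-theory.
\emph{Quart. J. Math. Oxford Ser. (2)}, 17:165--193, 1966.

\bibitem[BH26]{BH26}
T.~Bachmann and M.~J. Hopkins.
Motivic Eilenberg--Mac Lane spaces at the characteristic.
arXiv:2611.02320, 2026.

\bibitem[Ful98]{Ful98}
W.~Fulton.
\emph{Intersection theory}.
Springer, second edition, 1998.

\bibitem[Gil05]{Gil05}
H.~Gillet.
$K$-theory and intersection theory.
In \emph{Handbook of $K$-theory}. Springer, 2005.

\bibitem[Gow05]{Gow05}
R.~Goward.
A simple algorithm for principalization of monomial ideals.
\emph{Trans. Amer. Math. Soc.}, 357, 2005.

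\bibitem[GS87]{GS87}
H.~Gillet and C.~Soul\'e.
Intersection theory using Adams operations.
\emph{Invent. Math.}, 90:243--277, 1987.

\bibitem[Hau12a]{Hau12a}
O.~Haution.
Reduced Steenrod operations and resolution of singularities.
\emph{J. K-Theory}, 9, 2012. arXiv:1006.1480.

\bibitem[Hau12b]{Hau12b}
O.~Haution.
Integrality of the Chern character in small codimension.
\emph{Adv. Math.}, 231, 2012. arXiv:1103.4084.

\bibitem[KR18]{KR18}
A.~A. Khan and D.~Rydh.
Virtual Cartier divisors and blow-ups.
arXiv:1802.05702, version of May 2019.

\bibitem[LS16]{LS16}
P.~Lowrey and T.~Sch\"urg.
Derived algebraic cobordism.
\emph{J. Inst. Math. Jussieu}, 15, 2016.

\bibitem[Mac36]{Mac36}
S.~MacLane.
A construction for absolute values in polynomial rings.
\emph{Trans. Amer. Math. Soc.}, 40:363--395, 1936.

\bibitem[Pop19]{Pop19}
D.~Popescu.
On a question of Swan. With an appendix by K.~\v{C}esnavi\v{c}ius.
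\emph{Algebr. Geom.}, 6, 2019. arXiv:1803.06956.

\bibitem[Pri20]{Pri20}
E.~Primozic.
Motivic Steenrod operations in characteristic $p$.
\emph{Forum Math. Sigma}, 8, 2020.

\bibitem[RG71]{RG71}
M.~Raynaud and L.~Gruson.
Crit\`eres de platitude et de projectivit\'e.
\emph{Invent. Math.}, 13:1--89, 1971.

\bibitem[Tev14]{Tev14}
J.~Tevelev.
On a question of Teissier.
\emph{Collect. Math.}, 65, 2014.

\bibitem[Tho87]{Tho87}
R.~W. Thomason.
Algebraic $K$-theory of group scheme actions.
In \emph{Algebraic topology and algebraic $K$-theory}, Ann. of Math. Stud. 113. Princeton Univ. Press, 1987.

\bibitem[Vis07]{Vis07}
A.~Vishik.
Symmetric operations in algebraic cobordism.
\emph{Adv. Math.}, 213, 2007.

\bibitem[Vis16]{Vis16}
A.~Vishik.
Symmetric operations for all primes and Steenrod operations in algebraic cobordism.
\emph{Compos. Math.}, 152, 2016.

\bibitem[Wei89]{Wei89}
C.~Weibel.
Homotopy algebraic $K$-theory.
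In \emph{Algebraic $K$-theory and algebraic number theory}, Contemp. Math. 83. Amer. Math. Soc., 1989.

\end{thebibliography}
\end{document}
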